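\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
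\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Genus bounds with a power saving]{Genus bounds with a power saving on very general surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32Q45, 14H50. Secondary: 14J70, 14F18}
\keywords{Algebraic hyperbolicity, genus bounds, multiplier ideals, heights}

\begin{abstract}
We show that a curve $C$ of degree $dk$ and geometric genus $g$ on a very general surface $X\subset\PP^3$ of degree $d\geq 5$ satisfies $2g-2\geq K_X\cdot C-k\min\{d/2,\,10^8d^{-1/4}\}$. In the bound of Coskun and Riedl the error term is $(d-1)k$. As a consequence, $X$ is algebraically hyperbolic with constant $d-4-O(d^{-5/4})$.
\end{abstract}

\maketitle

\section{Introduction}

Following Demailly \cite{Demailly}, a complex projective variety is called \emph{algebraically hyperbolic} if, for some $\epsilon>0$, the geometric genus of each integral curve $C$ on it satisfies
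$$2g(C)-2\geq\epsilon\deg(C).$$
A very general surface $X\subset\PP^3$ of degree $d\geq5$ has this property, by Xu \cite{Xu} for $d\geq6$ and by Coskun and Riedl \cite{CR} for $d=5$. The quantitative problem remains.

\begin{question}\label{ques-constant}
What is the largest constant $\epsilon(d)$ that works for a very general surface of degree $d$?
\end{question}

Tritangent plane sections show that $\epsilon(d)\leq d-3-\frac6d$, and it is natural to guess that equality holds. For $d\geq 6$, this would give a positive answer to the next question.

\begin{question}\label{ques-canonical}
Does every curve on a very general surface of degree $d\geq6$ satisfy $2g-2\geq K_X\cdot C=(d-4)\deg(C)$?
\end{question}

By the Noether--Lefschetz theorem, a curve on $X$ is cut out by a surface of some degree $k$. Sharpening work of Clemens \cite{Clemens}, Ein \cite{Ein} and Xu \cite{Xu}, Coskun and Riedl \cite{CR} proved that
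$$2g-2\geq dk(d-4)-(d-1)k.$$
Algebraic hyperbolicity has since been established in other ambient spaces and in higher dimension \cite{CR2,HI,LZ,Seo,Yeong}, but we know of no published improvement of this inequality. We prove that the coefficient $d-1$ can be replaced by one that tends to zero.

\begin{theorem}\label{thm-main}
Let $X\subset\PP^3$ be a very general surface of degree $d\geq5$. If $X$ contains an integral curve of degree $dk$ and geometric genus $g$, then
$$2g-2\ \geq\ dk(d-4)-k\cdot\min\left\{\frac d2,\ \frac{10^8}{d^{1/4}}\right\}.$$
\end{theorem}

The main content is the second term of the minimum. Its constant has not been optimized, and it takes over only for very large $d$. The first term is elementary, and is included to cover every degree. The theorem does not settle either question, but it gives the following.

\begin{corollary}
We have $d-4-10^8d^{-5/4}\leq\epsilon(d)\leq d-3-\frac6d$. In particular, given $\delta>0$, every integral curve $C\in|\OO_X(k)|$ on a very general surface of sufficiently large degree satisfies $2g-2\geq K_X\cdot C-\delta k$.
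\end{corollary}

The number $2g-2-K_X\cdot C$ is the degree of the normal sheaf of $C$. The method of \cite{ClemensRan,CR,Ein,Pacienza,Voisin} presents this sheaf as a quotient of the bundle $M_d$ of degree $d$ forms vanishing at a point. A bound on arbitrary quotients of $M_d$ cannot give an error term below $2k$, since evaluation at the node of a tangent plane section gives a quotient of degree $-2$. We therefore study the particular quotient $\lambda$ defined by the normal sheaf.

We view $C$ as a point $p\in\PP^3$ over a function field, and $\lambda$ as a functional on the forms through $p$. If $\lambda$ has negative degree, the Hodge index theorem on an auxiliary surface shows that the forms of low degree annihilating $\lambda$ cannot cut out a finite curvilinear scheme at $p$. If the degree is negative enough, we use multiplier ideals to show that they do.

Several ingredients are borrowed. Linear forms annihilating $\lambda$ play a central role in \cite{ClemensRan,LZ,Voisin}. We cut down log canonical centers as in \cite{AS,Kawamata}, and we use Viehweg's fiber product trick \cite{Viehweg}. Proposition \ref{prop-nef} combines Koll\'ar's specialization to a general projection \cite{Kollar} with a regularity argument modeled on \cite{Laz87}. Proposition \ref{prop-surfaces} is an argument of Grauert--M\"ulich type.

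\subsection*{Organization of the paper}
Section \ref{sec-prelim} sets up the family of curves, heights and multiplier ideals. In \S\ref{sec-small}, we prove the bound $d/2$ and exclude surfaces of low degree and small height through $p$. The Hodge index argument is in \S\ref{sec-hodge}, and \S\ref{sec-proof} completes the proof of Theorem \ref{thm-main}.

\section{Preliminaries}\label{sec-prelim}

All fields have characteristic zero. We freely use the standard facts on Harder--Narasimhan filtrations, regularity and multiplier ideals in \cite{PAG}. In particular, Harder--Narasimhan filtrations on curves commute with finite pullback, and the minimal slope $\mu_{\min}$ is additive under tensor products.

\subsection{The family of curves}
Let $S_a=H^0(\PP^3,\OO(a))$, and let $M_a$ be the kernel of $S_a\otimes\OO\to\OO(a)$. Fix integers $e=dk$ and $g$. The equations of the surfaces containing an integral curve of degree $e$ and geometric genus $g$ form a constructible $GL_4$-invariant subset of $S_d$. There are countably many pairs $(e,g)$, so it suffices to prove the inequality when this subset is dense.

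In that case, choose a family $\cC_0\to U_0$ of normalizations of such curves, where $U_0$ is \'etale over a general slice to the $GL_4$-orbits. Put $U=GL_4\times U_0$ and $\cC=GL_4\times\cC_0$. After shrinking $U_0$, the map $U\to S_d$ is \'etale. The evaluation map $f:\cC\to\PP^3$ is equivariant, hence smooth and surjective.

Let $\Bbbk$ be an algebraic closure of $\CC(U)$. Over $\Bbbk$ we have the generic form $F$, the smooth surface $X=V(F)$, and the geometric generic fiber $f:C\to X$. Write $T=T_{\cC/\PP^3}|_C$. By \cite[\S2]{CR}, the normal sheaf of $f$ fits into an exact sequence
\begin{equation}\label{eq-normal}
0\to T\to M_d|_C\to N_{f/X}\to0 .
\end{equation}

\emph{Degrees of sheaves on $C$, or on a finite cover of $C$, are always divided by the degree of $\OO(1)$.} Thus $\deg M_a=-a$ and $\deg N_{f/X}=\frac{2g-2}{e}-(d-4)$. We assume throughout that $\deg N_{f/X}<0$, since otherwise the theorem holds. Let $N$ be $N_{f/X}$ modulo torsion, and write
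$$\lambda:M_d|_C\twoheadrightarrow N,\qquad \nu=-\deg N>0 .$$
Then $2g-2\geq(d-4-\nu)e$, so our task is to prove
\begin{equation}\label{eq-goal}
\nu\leq\min\{1/2,\ 10^8d^{-5/4}\}.
\end{equation}

Let $\KK$ be an algebraic closure of $\Bbbk(C)$, and let $p\in X(\KK)$ be the point given by $f$. From now on, forms and subvarieties are taken over $\KK$ unless we say otherwise. A bundle on $C$ and its fiber over $\KK$ are denoted by the same letter. So $M_a$ is the space of degree $a$ forms vanishing at $p$, and $\lambda$ is a linear functional on $M_d$. Derivations of $\KK$ act on forms through their coefficients, and $F_{x_i}$ denotes a partial derivative.

\begin{lemma}\label{lem-kernel}
The kernel of $\lambda$ consists of the forms $\partial F$, where $\partial$ is a derivation of $\KK$ over $\CC(p)$. It contains $F$ and $M_1F_{x_i}$ for all $i$. It does not contain $M_d\cap\sum_iS_1F_{x_i}$.
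\end{lemma}

\begin{proof}
The tangent space of $\cC$ at its geometric generic point is the space of derivations of $\KK$ over $\CC$. It embeds in $S_d\oplus T_p\PP^3$ by $\partial\mapsto(\partial F,\partial p)$, and the first claim restates \eqref{eq-normal}. By equivariance, this tangent space contains $(-vF,v(p))$ for every linear vector field $v$. The fields vanishing at $p$ give the second claim. Finally, choose $v$ with $v(p)$ tangent to $X$ but not to $C$. Then $vF\in M_d$. If $\lambda(vF)=0$, then $(0,v(p))$ would be tangent to $\cC$, contrary to the choice of $v$.
\end{proof}

\subsection{Heights}
A subspace $W\subset\KK^n$ determines a subbundle of a trivial bundle on a finite cover $C'$ of $C$. Its \emph{height} is $h(W)=-\deg W\geq0$. The height of a nonzero vector is that of the line it spans. We have $h(p)=1$, $h(F)=0$ and $h(M_a)=a$. Heights of forms add under multiplication and do not increase under partial differentiation.

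Let $H$ be the hyperplane class. For an integral subvariety $Y\subset\PP^3_\KK$ with closure $\overline Y\subset\PP^3\times C'$, put $h(Y)=\overline Y\cdot H^{\dim Y+1}\geq 0$, normalized as above. Extend this linearly to cycles. If a form $G$ of degree $a$ does not vanish on $Y$, then, because $H$ is nef,
\begin{equation}\label{eq-bezout}
h(Y\cdot V(G))\leq a\,h(Y)+h(G)\deg Y .
\end{equation}
On a variety over $C'$, we write $\phi$ for the pullback of a class of degree $1$ on $C'$. The next statement is a version of the absolute Siegel lemma of Roy and Thunder \cite{RT}.

\begin{lemma}\label{lem-siegel}
Let $W\subset\KK^n$ be a subspace.
\begin{enumerate}
\item If $\mu_{\min}(W)>-t$, then $W$ is spanned by vectors of height less than $t$.
\item If $W'\subset W$ has codimension $r>0$ and $t>h(W)/r$, then $W\setminus W'$ contains a vector of height less than $t$.
\end{enumerate}
\end{lemma}

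\begin{proof}
Suppose that the vectors of height less than $t$ span a proper subspace. Work on a cover $C'$ where both spaces are defined, and let $\xi=c_1(\OO(1))$ on the bundle of lines in $W$. Then $\xi-t\phi$ is nonnegative on every curve outside a proper closed subset. By \cite{BDPP} it is pseudoeffective. Hence $\mu_{\max}(W^\vee)\geq t$, which proves (1).

For (2), let $W''$ be the step of the Harder--Narasimhan filtration formed by the slopes greater than $-t$. Since $\deg W''\leq0$, the quotient $W/W''$ has degree at least $-h(W)$. So its rank is at most $h(W)/t<r$. Hence $W''\not\subset W'$, and we apply (1) to $W''$.
\end{proof}

Let $I_{Y,a}\subset S_a$ be the space of forms vanishing on $Y$, and let $n_Y(a)$ be its codimension.

\begin{lemma}\label{lem-curve}
Let $Y\subset\PP^3_\KK$ be an integral curve and let $a,m\geq1$. Then
$$h(I_{Y,a})\leq2a^2h(Y)\qquad\text{and}\qquad n_Y(ma)\geq m(n_Y(a)-1).$$
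\end{lemma}

\begin{proof}
Put $\delta=\deg Y$. Applying \eqref{eq-bezout} to planes defined over $\Bbbk$, we find infinitely many points of $Y$ of height at most $h(Y)/\delta$. Evaluation at $n_Y(a)$ suitable ones embeds $S_a/I_{Y,a}$, with full rank, in a sum of line bundles of degree at most $a\,h(Y)/\delta$. Since $n_Y(a)\leq a\delta+1$, the first inequality follows. The second follows from the inequality $\dim V_1V_2\geq\dim V_1+\dim V_2-1$ for nonzero finite-dimensional subspaces of the coordinate ring of $Y$.
\end{proof}

For $1\leq a\leq d$, define the \emph{annihilator} of $\lambda$ in degree $a$ by
$$I_a=\{G\in M_a:\lambda(G\,S_{d-a})=0\}.$$
Note that $S_1I_a\subset I_{a+1}$ for $a<d$. The bundle $M_a/I_a$ is a subsheaf of $S_{d-a}^\vee\otimes N$. If its rank is $r$, its degree is therefore at most $-r\nu$, and
\begin{equation}\label{eq-ann}
0\leq h(I_a)\leq a-r\nu .
\end{equation}
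Since $M_1S_{d-1}=M_d$, we have $I_1\neq M_1$.

\subsection{Multiplier ideals}
A \emph{$\QQ$-ideal} on $\PP^3_\KK$ is a formal product $\fd=\prod\fa_i^{c_i}$ of nonzero ideal sheaves with rational exponents $c_i\geq0$. We say that $\fd$ has \emph{type $(a,t)$} if each $\fa_i$ is generated by forms of degree at most $a_i$ and height at most $t_i$, where $\sum c_ia_i\leq a$ and $\sum c_it_i\leq t$. We write $\JJ(\fd)$ for the multiplier ideal, $\fm$ for the ideal of $p$, and $\alpha(E)$ for the log discrepancy of a prime divisor $E$ over $\PP^3$.

\begin{lemma}\label{lem-positivity}
Let $\fd$ have type $(a,t)$, and let $m>a-1$ be an integer. Then $\JJ(\fd)(m)$ is globally generated and has no higher cohomology. Moreover, $W=H^0(\JJ(\fd)(m))\subset S_m$ satisfies $\mu_{\min}(W)\geq-t$.
\end{lemma}

\begin{proof}
By Nadel vanishing, $\JJ(\fd)$ is $m$-regular. This gives the first claim.

The generators of $\fa_i$ spread out to divisors on $\PP^3\times C'$ for some cover $C'$, and these define an ideal $\overline\fa_i$. On a log resolution write $\overline\fa_i\cdot\OO=\OO(-E_i)$. The class $a_iH+t_i\phi-E_i$ is nef, because $\OO(-E_i)$ is a quotient of a sum of line bundles that become nef after adding $a_iH+t_i\phi$.

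On $(\PP^3)^n\times C'$, let $\JJ_n$ be the multiplier ideal of the product of the $n$ pullbacks of $\prod\overline\fa_i^{\,c_i}$. If $L$ is a line bundle on $C'$ with $\deg L>nt+\deg\omega_{C'}$, then Nadel vanishing gives
$$H^1\big(\JJ_n\otimes(\OO(m,\dots,m)\boxtimes L)\big)=0 .$$
By the product formula \cite[Proposition 9.5.22]{PAG} on the generic fiber, the direct image of this sheaf on $C'$ is a subsheaf of $W^{\otimes n}\otimes L$ of full rank. Hence $H^1(Q^{\otimes n}\otimes L)=0$ for every quotient bundle $Q$ of $W$. Taking $L$ of least possible degree, Riemann--Roch gives $n\mu(Q)+nt+O(1)\geq0$. Now let $n\to\infty$.
\end{proof}

Suppose that $\fd$ is log canonical but not klt at $p$. By \cite[Proposition 1.5 and Theorem 1.6]{Kawamata}, there is a smallest log canonical center $Y$ through $p$, and it is normal at $p$. In this situation we say that $\fd$ \emph{has center $Y$}.

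\begin{lemma}\label{lem-center}
Suppose that $\fd$ has center $Y$ and type $(a,t)$, where $a\leq d$ is a positive integer and $t<\nu$. Then there are arbitrarily small $\eta,\eta'>0$ such that $\fd'=\fd^{1-\eta}\II_Y^{\eta'}$ satisfies $\JJ(\fd')=\II_Y$ near $p$, and
$$H^0(\JJ(\fd')(m))\subset I_m\quad\text{for all } m\leq d.$$
In particular, $I_a$ contains local generators of $\II_Y$ at $p$.
\end{lemma}

\begin{proof}
Let $\eta'$ be the log canonical threshold at $p$ of $\II_Y$ with respect to $\fd^{1-\eta}$. It tends to $0$ with $\eta$. Fix a log resolution, and consider the divisors on it whose image contains $p$. For small $\eta$, any such divisor with log discrepancy $0$ for $\fd'$ maps into $Y$ and also has log discrepancy $0$ for $\fd$. By minimality it maps onto $Y$. Hence $\JJ(\fd')=\II_Y$ near $p$.

By Lemma \ref{lem-positivity}, for small $\eta$ all slopes of $H^0(\JJ(\fd')(d))\subset M_d$ exceed $-\nu$. So $\lambda$ vanishes on this space, which gives the inclusions. The same lemma shows that $\JJ(\fd')(a)$ is globally generated.
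\end{proof}

\begin{lemma}\label{lem-cut}
Suppose that the zero locus of $\fd$ has dimension $1$ and that $\fd$ has center a curve $Y$. Let $\fe=\prod\fb_i^{c_i}$, where $\sum c_i=1$ and each $\fb_i$ vanishes at $p$ but not on all of $Y$. Then $\fd\fe^s$ has center $p$ for some rational $0<s\leq1$.
\end{lemma}

\begin{proof}
Let $s>0$ be the log canonical threshold at $p$ of $\fe$ with respect to $\fd$. The center of $\fd\fe^s$ lies in $Y$ and in the zero locus of $\fe$, so it is $p$.

Take a log resolution of $\fd\fm$ and a general plane $\Pi$ through $p$. The strict transform of $\Pi$ moves in a free linear system and gives a log resolution of $\fd|_\Pi$. By the restriction theorem \cite[Theorem 9.5.1]{PAG}, $\fd|_\Pi$ is not klt at $p$, which is an isolated point of its zero locus. Adjunction then yields a divisor $E$ over $p$ with $\alpha(E)\leq\ord_E\fd+\ord_E\fm$. Since $\ord_E\fe\geq\ord_E\fm>0$, we get $s\leq1$.
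\end{proof}

\section{Lines and surfaces of small height}\label{sec-small}

We begin with the first half of \eqref{eq-goal}.

\begin{proposition}\label{prop-half}
We have $\nu\leq1/2$.
\end{proposition}

\begin{proof}
Suppose that $\nu>1/2$. By \eqref{eq-ann}, $I_1$ has codimension $1$ in $M_1$, so it defines a line $\ell$ through $p$. Put $Q=S_1/I_1$. Then $\lambda$ factors through the bundle $V=(M_1/I_1)\otimes\Sym^{d-1}Q$ of degree $d$ forms on $\ell$ vanishing at $p$. As $X$ contains no lines, $F$ gives a nonzero section of $V$. Since $V$ also has a negative quotient, $Q$ is not semistable.

Let $h_1>h_0\geq0$ be the slopes of $Q$. The quotient of degree $h_0$ defines a point $o\in\ell$. Filter $\Sym^{d-1}Q$ by order of vanishing at $o$. The induced filtration $V=V_0\supset V_1\supset\cdots$ has graded pieces of degrees
$$\delta_i=(d-i)h_0+(i+1)h_1-1,\qquad 0\leq i\leq d-1 .$$
Let $m$ be the largest index with $F\in V_m$, and let $u$ be the largest index with $\lambda(V_u)\neq0$. Then $\delta_m\geq0$ and $\delta_u<-1/2$. Thus $m>u$ and $\delta_m+1>2(\delta_u+1)$, which forces $m\geq2u+2$.

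By Lemma \ref{lem-kernel}, no linear combination of the $F_{x_i}|_\ell$ vanishes at $o$ to order exactly $u$. Since $X$ is smooth, $u\geq1$. If $u\geq2$, then $\ell$ has contact at least $5$ with $X$ at $o$. If $u=1$, the contact is at least $4$, and the two partial derivatives of $F$ normal to $\ell$ have linearly dependent $1$-jets at $o$ along $\ell$. In both cases the flag $(o,\ell)$ imposes five independent conditions on $F$. The flag variety has dimension $5$, so the generic form $F$ admits only finitely many such flags, all defined over $\Bbbk$. Then $p\in\ell\cap X$ is defined over $\Bbbk$, which is absurd.
\end{proof}

Next we bound all the slopes of $M_d$.

\begin{proposition}\label{prop-nef}
If $d\geq10^6$, then $\mu_{\min}(M_d|_C)\geq-12/\sqrt d$.
\end{proposition}

\begin{proof}
We first work over $\CC$. Let $3\leq s\leq\sqrt d$, and let $\psi:\PP^2\to\PP^3$ be given by four general forms of degree $s$. Subschemes of length $4$ in $\PP^2$ depend on $8$ parameters, and lying in a fiber of $\psi$ imposes $9$ conditions on the forms. So the fibers of $\psi$ have length at most $3$, and they impose independent conditions on conics. We obtain an exact sequence
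$$0\to\eE\to H^0(\OO_{\PP^2}(2))\otimes\OO_{\PP^3}\to\psi_*\OO_{\PP^2}(2)\to0,$$
where $\eE$ is locally free of rank $6$ and $\det\eE=\OO(-s^2)$. Dualizing gives
$$0\to\OO^{\oplus6}\to\eE^\vee\to\psi_*\OO_{\PP^2}(4s-5)\to0 .$$
Hence $\eE^\vee$ is $0$-regular, and $\eE\cong(\bigwedge^5\eE^\vee)(-s^2)$ is $s^2$-regular. In particular $H^1(\eE(d))=0$. This means that $H^0(\OO_{\PP^2}(2))\otimes S_d\to H^0(\OO_{\PP^2}(sd+2))$ is onto, so $H^1((\psi^*M_d)(2))=0$. Also $H^2((\psi^*M_d)(1))=0$. Therefore $\psi^*M_d$ is $3$-regular, and the $\QQ$-twist $M_d\langle\frac3sH\rangle$ is nef on $\psi(\PP^2)$.

We claim that $d$ is a sum of squares of integers $s_i\geq\sqrt d/4$. Put $r=\lfloor\sqrt d/3\rfloor-1\geq332$. For a suitable $r'\in\{r,r+1\}$, we have $d=8r^2+r'^2+2y$ with an integer $0\leq y\leq18r+18$. Write $y=\sum_{i=1}^4y_i^2$. Then
$$d=r'^2+\sum_{i=1}^4\big((r+y_i)^2+(r-y_i)^2\big),$$
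and $r-\sqrt{18r+18}\geq\frac34(r+2)\geq\sqrt d/4$.

The sum of the corresponding cycles $\psi_{i*}[\PP^2]$ is a surface of degree $d$ on which $M_d\langle cH\rangle$ is ample for every rational $c>12/\sqrt d$. Ampleness is open in families, so the same holds on $X$.
\end{proof}

\begin{proposition}\label{prop-surfaces}
Let $d\geq10^6$. If a nonzero form $G\in M_j$ has height at most $\nu$, then $j>d^{1/4}/11$.
\end{proposition}

\begin{proof}
Replacing $G$ by an iterated partial derivative, we may assume that $G(p)=0$ and $G_{x_i}(p)\neq0$ for some $i$. Put $\mu=12/\sqrt d$. By Proposition \ref{prop-nef}, $\nu\leq\mu$. A quotient bundle $Q$ of $T$ of rank $r$ gives, by \eqref{eq-normal}, a quotient of $M_d|_C$ of rank $r+1$ and degree $\deg Q+\deg N_{f/X}<\deg Q$. Hence $\mu_{\min}(T)\geq-2\mu$.

Let $\gG\subset M_j|_C$ be the step of the Harder--Narasimhan filtration formed by the slopes at least $-\mu$. It contains $G$. By uniqueness of the filtration, after shrinking $U_0$ it comes from an equivariant subbundle of $f^*M_j$ on $\cC$. Differentiation along the fibers of $f$ gives an $\OO_C$-linear map
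$$\gG\otimes T\to M_j/\gG .$$
Let $\gG'\subset M_j$ be the preimage of the saturation of its image. Then $\mu_{\min}(\gG')\geq-3\mu$.

By equivariance, the derivative of $G$ in the direction given by a linear vector field $v$ is $-vG$ modulo $\gG$. Taking fields with $v(p)=0$, we get $M_1G_{x_i}\subset\gG'$. So $\gG'$ generates $\fm$ at $p$. By Lemma \ref{lem-siegel}(1), for each $\tau>3\mu$ there are three forms of degree $j$ and height less than $\tau$ that meet transversally at $p$. Apply \eqref{eq-bezout} three times, keeping the component through $p$ each time. We get $1=h(p)\leq3j^2\tau$. Hence $j^2\geq\sqrt d/108$.
\end{proof}

\section{Isolated points and the Hodge index theorem}\label{sec-hodge}

The goal of this section is Corollary \ref{cor-isolated}. The only numerical assumption used here is $\nu>0$. Let $\KK_1\subset\Bbbk(C)$ be the field generated over $\CC$ by the point $(p,[\lambda])$ of the projective bundle of quotients of $M_d$.

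\begin{proposition}\label{prop-hodge}
There is no form $B$ defined over $\KK_1$, of degree $n$, such that
$$B(p)\neq0,\qquad\lambda(B\,M_{d-n})=0,\qquad n+h(B)\leq d/8 .$$
\end{proposition}

\begin{proof}
Suppose that $B$ exists. We construct a surface on which a union of conjugates of $C$ has class close to $dH$.

\emph{The surface.} The functional $\lambda$ extends uniquely to a functional $\tilde\lambda$ on $S_d$ that kills $BS_{d-n}$. Scale it so that one of its coordinates is $1$. Its coordinates then generate $\KK_1$ over $\CC(p)$. Let $\rho$ be the transcendence degree of this extension.

Let $\tilde\lL\subset S_d$ be the common kernel of $\tilde\lambda$ and of all $\partial\tilde\lambda$, where $\partial$ is a derivation of $\KK$ over $\CC(p)$. This subspace is defined over $\KK_1$ and has codimension $\rho+1$. By Lemma \ref{lem-kernel}, $(\partial\tilde\lambda)(F)=-\tilde\lambda(\partial F)=0$, so $F\in\tilde\lL$. In the same way $B^2S_{d-2n}\subset\tilde\lL$, because the derivatives of a multiple of $B^2$ are multiples of $B$. Hence $\lL=\tilde\lL\cap M_d$ has codimension $\rho+2$ and contains $F$.

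Let $Z$ be a smooth complex projective variety with function field $\KK_1$, so that $\dim Z=\rho+3$. After blowing up, we may assume that $p$, $[\tilde\lambda]$ and $[B]$ define morphisms from $Z$ to projective spaces, and that $\lL\subset\tilde\lL\subset S_d\otimes\OO_Z$ are subbundles. The total space of $\lL$ has dimension $\dim S_d+1$. This is also the transcendence degree of $\CC(p,F)$ over $\CC$. So $F$ is the generic point of the total space of $\lL$.

It follows that, over $\Bbbk$, the locus in $Z$ where $F\in\lL$ is a smooth curve. Its components are Galois conjugate, each dominates the complex variety $Z$, and one of them is $C$. Likewise, the locus where $F\in\tilde\lL$ is the geometric generic fiber of the total space of $\tilde\lL$ over $S_d$, so it is a smooth projective surface. Let $S$ be the component containing $C$, and let $\Gamma\subset S$ be the zero divisor of $F$ as a section of $\tilde\lL/\lL$. Then $\Gamma$ is a sum of conjugates of $C$.

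We divide all intersection numbers on $S$ by $H\cdot\Gamma$. With this convention, $A\cdot\Gamma=\deg A|_C$ for every divisor $A$ on $Z$ defined over $\CC$. If such a divisor is effective, it contains neither $S$ nor a component of $\Gamma$.

\emph{The divisors.} Let $L$ be the pullback of $\OO(1)$ under $[\tilde\lambda]$, so that $\tilde\lambda:S_d\otimes\OO_Z\to L$ is surjective. After a further blowup, the image of $M_d$ is $L(-D)$ for an effective divisor $D$. The class $L-D$ restricts to $N$ on $C$. Since $M_d(1)$ is globally generated, $L+H-D$ is nef.

Put $\ell=L\cdot\Gamma$. By Lemma \ref{lem-kernel}, for some $i$ the map $y\mapsto\tilde\lambda(yF_{x_i})$ induces a nonzero map $\OO_C(1)=S_1/M_1\to L|_C$. Hence $\ell\geq1$.

Evaluation at $p$ identifies $\tilde\lL/\lL$ with $\OO(dH-E)$ for an effective divisor $E$. So $\Gamma\sim dH-E$ on $S$. Let $R$ be the divisor $B(p)=0$ on $Z$. Its class is $nH$ plus the pullback of $\OO(1)$ under $[B]$. Hence $R$ is nef and $R\cdot\Gamma=n+h(B)\leq d/8$. The inclusion $B^2S_{d-2n}\subset\tilde\lL$ gives $E\leq2R$.

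On the scheme $D$, the surjection $\tilde\lambda$ factors through evaluation at $p$. This gives $L|_D\cong\OO(dH)|_D$. Since $\tilde\lambda$ kills $BS_{d-n}$, it also gives $D\leq R$.

\emph{The inequality.} We have $\Gamma^2\geq d-2R\cdot\Gamma\geq3d/4$. For a nef class $A$ on $S$, the Hodge index theorem gives
$$A\cdot R\leq\frac{2(A\cdot\Gamma)(R\cdot\Gamma)}{\Gamma^2}\leq\frac13A\cdot\Gamma .$$
Therefore $dH\cdot A=A\cdot\Gamma+A\cdot E\leq\frac53A\cdot\Gamma$. Moreover, $dH\cdot D=L\cdot D\leq L\cdot R\leq\ell/3$. Taking $A=L+H-D$, we find
$$\frac53(1-\nu)\ \geq\ dH\cdot(L+H)-dH\cdot D\ \geq\ \ell+1-\frac\ell3\ \geq\ \frac53 .$$
This contradicts $\nu>0$.
\end{proof}

\begin{corollary}\label{cor-isolated}
Let $1\leq m\leq d/216$. Near $p$, the scheme defined by $I_m$ is not a finite subscheme of a smooth curve. In particular, no $\QQ$-ideal of type $(m,t)$ with $t<\nu$ has center $p$.
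\end{corollary}

\begin{proof}
The second claim follows from the first by Lemma \ref{lem-center}. Suppose that the first fails, and let $\fq\subset\OO_p$ be the ideal generated by $I_{3m}$. Then $\fq$ also defines a nonempty finite subscheme of a smooth curve, so it has three generators. We trivialize $\OO(1)$ near $p$ by $x_0$.

We first show that $I_{9m}\subset\fq$. Let $\fa$ be generated by three general members of $I_m$, and put $\JJ=\JJ(\fa^3)$. By the Skoda-type theorem \cite[Proposition 1.1]{EL}, we have $\JJ\subset\fa$, and for $n\geq3m$ every section of $\JJ(n)$ lies in the homogeneous ideal of the three generators. So $p$ is an isolated zero of $\JJ$, and $\lambda$ kills $H^0(\JJ(d))$. Let $\JJ'$ be trivial at $p$ and equal to $\JJ$ elsewhere. By Lemma \ref{lem-positivity}, the map $H^0(\JJ'(n))\to\OO_p/\JJ_p$ is onto for $n\geq3m$.

Given $G\in I_{9m}$, choose $G'\in H^0(\JJ'(3m))$ with $G'\equiv G$ modulo $\JJ_p$. Given $P\in S_{d-3m}$, choose $P'\in H^0(\JJ'(d-9m))$ with $P'\equiv P$ modulo $\JJ_p$. Then $G'P-GP'\in H^0(\JJ(d))$, so $\lambda(G'P)=\lambda(GP')=0$. Thus $G'\in I_{3m}$, and $G\in\fq$ as claimed.

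The space $I_{3m}$ is defined over $\KK_1$ and has height at most $3m$ by \eqref{eq-ann}. The entries of its reduced echelon basis are, up to sign, Pl\"ucker coordinates divided by a fixed one. So the members of this basis are defined over $\KK_1$ and have height at most $3m$. By Nakayama's lemma, three of them, say $G_1,G_2,G_3$, generate $\fq$.

Write $p=(1:p_1:p_2:p_3)$. Taking divided differences gives
$$G_i=\sum_{l=1}^3G_{il}\,(x_l-p_lx_0),$$
where $G_{il}$ is linear in the coefficients of $G_i$ and has degree less than $3m$ in $p_1,p_2,p_3$. The form $B=\det(G_{il})$ is defined over $\KK_1$. It generates the socle of the complete intersection $\OO_p/\fq$ \cite[Corollary 2.3.10]{BH}, so $B\notin\fq$. It has degree $n=9m-3$ and height at most $18m$, so $n+h(B)\leq d/8$. By Cramer's rule, $\lambda(BM_{d-n})=0$.

Proposition \ref{prop-hodge} now forces $B(p)=0$. Then $P\mapsto\lambda(BP)$ is defined on $S_{d-n}$ and factors through evaluation at $p$. It gives a map from a line bundle of degree $d-n-h(B)>0$ to $N$, which must vanish. Hence $B\in I_n\subset\fq$, a contradiction.
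\end{proof}

\section{Log canonical centers and degree estimates}\label{sec-proof}

To finish the proof we construct a $\QQ$-ideal whose center is a curve $Y$, and then cut $Y$ down to $p$. The cutting is done mostly by $F$, which has height $0$. The price is that the resulting $\QQ$-ideal has degree close to $d$, which is too large for Corollary \ref{cor-isolated}. The following lemma uses the genericity of $F$ to return to low degree. It is analogous to the classical fact that equisingular deformations satisfy the adjoint conditions.

\begin{lemma}\label{lem-conductor}
Let $\fd_0$ be a $\QQ$-ideal defined over an algebraically closed subfield $\KK_0\subset\KK$. Let $\partial$ be a derivation of $\KK$ over $\KK_0$, and let $0\leq\theta<1$ be rational. Then
$$(\partial F)\cdot\JJ(\fd_0)\subset\JJ(\fd_0\cdot(F)^\theta).$$
\end{lemma}

\begin{proof}
Work on a standard affine chart with coordinates $x=(x_1,x_2,x_3)$. Let $u\in\JJ(\fd_0)$, and let $E$ be a prime divisor over the chart. We must show that
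$$\ord_E(u\,\partial F)+\alpha(E)>\ord_E\fd_0+\theta\ord_EF .$$
This is clear when $\ord_EF=0$. Since $\theta<1$, it is therefore enough to prove that
\begin{equation}\label{eq-order}
\ord_E(u\,\partial F/F)+\alpha(E)\geq\ord_E\fd_0 .
\end{equation}

Take a log resolution of $\fd_0$ over $\KK_0$. On an open set meeting the center of $E$, choose \'etale coordinates $y_1,y_2,y_3$, defined over $\KK_0$, in which $\fd_0$ and the exceptional divisor are monomial. Put $\omega=\bigwedge_i dy_i/y_i$, and write $u\,dx_1\wedge dx_2\wedge dx_3=u'\omega$. Because $u\in\JJ(\fd_0)$, the divisor of $u'$ on this open set is at least the divisor of $\fd_0$. Hence
$$\ord_Eu+\alpha(E)\geq\ord_E\fd_0+\ord_E\omega+1 .$$
So \eqref{eq-order} holds if $(\partial F/F)\,\omega$ has at most a simple pole along $E$.

Regard $\partial$ as the derivation of $\KK(x)$ that kills $\KK_0(x)$. In particular, it kills the $y_i$. Choose \'etale coordinates at a general point of $E$, one of which defines $E$, and let $\tilde\partial$ be the extension of $\partial|_\KK$ that kills them. Then $\tilde\partial w/w$ is regular along $E$ for every nonzero rational function $w$. The derivation $\tilde\partial-\partial$ is $\KK$-linear, so it is determined by its values $\tilde\partial y_i$ on the $y_i$. This gives
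$$\frac{\partial F}F\,\omega=\frac{\tilde\partial F}F\,\omega-\sum_i\frac{\tilde\partial y_i}{y_i}\,\omega_i,$$
where $\omega_i$ is obtained from $\omega$ by replacing $dy_i/y_i$ with $dF/F$. The forms $\omega$ and $\omega_i$ are wedge products of logarithmic differentials, so they have at most simple poles along $E$.
\end{proof}

We will use the following estimate for a surface $\Sigma\subset\PP^3$ of degree $j$ and an integer $m\geq j-1$:
\begin{equation}\label{eq-hilbert}
\frac j6(m+2)(m+3)\ \leq\ n_\Sigma(m)=\sum_{i=0}^{j-1}\binom{m-i+2}2\ \leq\ \frac j2(m+1)(m+2).
\end{equation}
The lower bound compares the average of these $j$ terms with the average over $0\leq i\leq m$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{eq-goal} and Proposition \ref{prop-half}, it remains to derive a contradiction from $\nu>10^8d^{-5/4}$. Since $\nu\leq1/2$, this assumption gives $d>10^6$. Put
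$$t=\nu/4,\qquad b=\lfloor d/1000\rfloor\geq d/1001 .$$
Then $tb^2>6$. By Corollary \ref{cor-isolated} with $m=3b$,
\begin{equation}\label{eq-nocenter}
\text{no $\QQ$-ideal of type $(3b,3t)$ has center $p$.}
\end{equation}

\emph{Step 1: curves of small height.} Let $\fb$ be the ideal generated by all forms through $p$ of degree at most $b$ and height at most $t$. Since $\dim M_b>b^3/6$, Lemma \ref{lem-siegel} gives a form in $M_b$ of height less than $6/b^2<t$. So $\fb\neq0$.

Let $G_1$ be a form through $p$ of height at most $t$ and of least possible degree $j$. It is irreducible. Put $\Sigma=V(G_1)$. By Proposition \ref{prop-surfaces},
\begin{equation}\label{eq-jtb}
j\geq3\qquad\text{and}\qquad jtb>\frac{10^8}{11\cdot4\cdot1001}>2000 .
\end{equation}

The form of height less than $6/b^2$ has an irreducible factor $P_1$ through $p$, of some degree $j'$ with $j\leq j'\leq b$. By \eqref{eq-hilbert}, the multiples of $P_1$ have codimension greater than $j'b^2/6$ in $M_b$. So there is a form $P_2\in M_b$, prime to $P_1$, of height less than $6/(j'b)<t$. Thus $V(\fb)$ is contained in the curve $V(P_1,P_2)$.

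Let $\yY$ be the set of integral curves through $p$ in $V(\fb)$. It is nonempty. Otherwise $\fb^c$ would have center $p$ for some $c\leq3$, contrary to \eqref{eq-nocenter}. Every $Y\in\yY$ lies on $\Sigma$ and satisfies
\begin{equation}\label{eq-Y}
h(Y)\leq12/b,\qquad n_Y(m)\leq1+m/t\quad\text{for }1\leq m\leq b .
\end{equation}
The first inequality is \eqref{eq-bezout} for $P_1$ and $P_2$. If the second failed, Lemma \ref{lem-siegel} would give a form in $M_m\setminus I_{Y,m}$ of height less than $t$.

\emph{Step 2: a complete intersection of low degree.} Since $j\geq3$, \eqref{eq-hilbert} gives
\begin{equation}\label{eq-half}
\tfrac12n_\Sigma(m)\geq1+\tfrac1{12}j(m+1)^2\qquad\text{for }m\geq j-1 .
\end{equation}
Let $a\geq j-1$ be the least integer such that $n_{Y_0}(a)\leq\frac12n_\Sigma(a)$ for some $Y_0\in\yY$. By \eqref{eq-Y} and \eqref{eq-half}, it exists and is at most $\max\{j-1,\lceil12/(jt)\rceil\}$.

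The multiples of $G_1$ have codimension greater than $ja^2/12$ in $I_{Y_0,a}$. By Lemma \ref{lem-curve}, $h(I_{Y_0,a})\leq24a^2/b$. So $I_{Y_0,a}$ contains a form $G_2$, prime to $G_1$, of height less than $288/(jb)<t$. The minimality of $j$ gives $a\geq j$. From \eqref{eq-jtb} and the minimality of $a$, we now obtain
\begin{equation}\label{eq-a}
a\leq\lceil12/(jt)\rceil\leq b/100,\qquad n_Y(a-1)>1+ja^2/12\quad\text{for all }Y\in\yY .
\end{equation}

Let $\fa=(G_1,G_2)$, and let $c\leq2$ be its log canonical threshold at $p$. Then $\fa^c$ has type $(2a,2t)$. By \eqref{eq-nocenter}, its center is a curve $Y$, which is smooth at $p$. If $Y\notin\yY$, then Lemma \ref{lem-cut} gives a $\QQ$-ideal $\fa^c\fb^s$ that violates \eqref{eq-nocenter}. Hence $Y\in\yY$.

By Lemma \ref{lem-center}, $I_{3b}$ contains local generators of $\II_Y$ at $p$. To contradict Corollary \ref{cor-isolated}, it is enough to find a form in $I_{2b}$ that does not vanish on $Y$.

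\emph{Step 3: cutting with $F$.} By the Noether--Lefschetz theorem, the forms of degree less than $d$ vanishing on a curve in $X_\KK$ have a common factor. Since $G_1$ and $G_2$ are coprime, $Y\not\subset X_\KK$. By \eqref{eq-a} and Lemma \ref{lem-siegel}, there is a form $G_3\in M_{a-1}$ of height less than $12/(ja)$ that does not vanish on $Y$. Put
$$\fa'=(G_1,G_3),\qquad\gamma=4a/d,\qquad\fe=(\fa')^{\gamma}(F)^{1-\gamma}.$$
We have $\gamma a+(1-\gamma)d\leq d-3a$ and $\gamma\,h(G_3)<48/(jd)<t$. So $\fe$ has type $(d-3a,t)$. By Lemma \ref{lem-cut}, for some $s\leq1$ the $\QQ$-ideal $\fa^c\fe^s$ has center $p$, and it has type $(d,3t)$.

Lemma \ref{lem-center} now gives a multiplier ideal $\JJ=\JJ(\fd_0\cdot(F)^\theta)$ such that
$$\JJ=\fm\ \text{ near }p,\qquad H^0(\JJ(2b))\subset I_{2b}.$$
Here $\theta<1$, and $\fd_0$ is a product of powers of $\fa$, $\fa'$ and $\fm$. We may take $\fd_0$ of type $(b,\nu)$, because $3a<b$ and $3t<\nu$.

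\emph{Step 4: returning to low degree.} The ideals $\fa$, $\fa'$ and $\fm$ depend only on $\Sigma$, on the classes of $G_2$ and $G_3$ modulo $G_1$, and on $p$. So $\fd_0$ is defined over an algebraically closed field $\KK_0\supset\CC$ whose transcendence degree over $\CC$ is at most $3n_\Sigma(a)+3$. By \eqref{eq-hilbert}, this is at most $4ja^2$.

The coefficients of $F$ are algebraically independent over $\CC$. Hence, as $\partial$ runs over the derivations of $\KK$ over $\KK_0$, the forms $\partial F$ fill a subspace of codimension at most $4ja^2$ in $S_d$. By Lemma \ref{lem-conductor}, they are all sections of the ideal sheaf
$$\fc=(\JJ:\JJ(\fd_0)).$$
The Hilbert function of a closed subscheme is nondecreasing, so $H^0(\fc(b))$ has codimension at most $4ja^2$ in $S_b$. On the other hand, \eqref{eq-a} and Lemma \ref{lem-curve} give
$$n_Y(b)\geq100\,(n_Y(a-1)-1)>4ja^2 .$$
So some $P\in H^0(\fc(b))$ does not vanish on $Y$.

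The ideal $\JJ(\fd_0)$ contains $\JJ$, so it is trivial at the generic point of $Y$. By Lemma \ref{lem-positivity}, some $P'\in H^0(\JJ(\fd_0)(b))$ does not vanish on $Y$. Then $PP'\in H^0(\JJ(2b))\subset I_{2b}$ does not vanish on $Y$. This is the desired contradiction.
\end{proof}

\begin{remark}
The exponent $5/4$ enters only through Proposition \ref{prop-surfaces}, by way of \eqref{eq-jtb}. Lemma \ref{lem-siegel} always produces a form through $p$ of height at most $\nu$ and degree $O(\nu^{-1/2})$. If the degree of such a form could also be bounded below by a constant times $\nu^{-1/2}$, the proof above would give
$$2g-2\geq\big(d-4-O(d^{-2})\big)\deg(C).$$
We do not know how to prove this lower bound.
\end{remark}

\end{document}
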